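# The Wiener test for three-dimensional elasticity: valid up to Poisson ratio 0.48, false near 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Wiener's criterion does not characterize regular boundary points for the three-dimensional Lamé system. For every Poisson ratio sufficiently close to 1/2, a finite-energy solution with smooth data can be unbounded at a boundary point where the complement has positive density. On the other hand, Wiener's condition is necessary for all elastic constants, and sufficient for all Poisson ratios in $(-1,0.4819]$. We also find the exact range in which the Lamé operator is positive with the Kelvin matrix as weight.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded open set with $0\in\partial\Omega$. Consider

$$Lu:=-\Delta u-\alpha\nabla\operatorname{div}u=f,\qquad f\in C_c^\infty(\Omega)^3,\quad u\in H_0^1(\Omega)^3. \tag{1}$$

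The operator is strongly elliptic for $\alpha>-1$. In terms of the Poisson ratio $\nu$, we have $\alpha=1/(1-2\nu)$, so the physical range $-1<\nu<1/2$ is $\alpha>1/3$.

Following Maz'ya [M1], the point $0$ is *regular* if, for every $f$, $u(x)\to0$ as $x\to0$ in $\Omega$. For $\alpha=0$, Wiener's theorem [W] says that this holds exactly when

$$\int_0^1\operatorname{cap}(\overline{B_r}\setminus\Omega)\,\frac{dr}{r^2}=\infty. \tag{W}$$

Here $\operatorname{cap}F=\inf\{\int|\nabla\theta|^2:\theta\in C_c^\infty,\ \theta=1\text{ near }F\}$. The problem is whether (W) is also the criterion for the Lamé system.

### Previous results

The fundamental (Kelvin) matrix of $L$ is

$$\Phi(x)=\frac{c_\alpha}{|x|}\big(I+(s-1)\,\omega\otimes\omega\big),\qquad \omega=\frac{x}{|x|},$$

where $\beta=1+\alpha$, $s=2\beta/(1+\beta)$ and $c_\alpha=1/(4\pi s)$.

To our knowledge, the best result for general domains is due to Luo and Maz'ya [LM]; see also the survey [M3]. They proved that the form $\int Lu\cdot\Phi u$ is positive definite for approximately $-0.194<\alpha<1.524$, and deduced that (W) is sufficient in that range. Physically, this covers $\nu$ up to about $0.17$. They also showed that positivity fails for $\alpha$ below about $-0.902$ or above about $39.45$. That limits the method, but does not decide regularity.

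For special geometries the known results are positive. Solutions are continuous up to the boundary in three-dimensional Lipschitz domains [DK], and cones produce no unbounded homogeneous solutions of locally finite energy [KMR]. Wiener's test is known to fail for certain fourth-order operators in high dimensions [MN].

### New results

Put $\alpha_*=(4\sqrt2-12)/7\approx-0.906$.

**Theorem A.** *There is $\alpha_0<\infty$ with the following property. If $\alpha>\alpha_0$, or if $-1<\alpha<\alpha_*$, there are a bounded connected open set $\Omega$ and $f\in C_c^\infty(\Omega)^3$ such that:*

- *$0\in\partial\Omega$, and $\partial\Omega\setminus\{0\}$ is smooth;*
- *$|B_r\setminus\Omega|\ge cr^3$ for $0<r<1$, so (W) holds;*
- *the solution of (1) is unbounded near $0$.*

Thus the answer to the problem is negative, even for physically admissible materials.

Next define

$$\Theta=\frac{\alpha^4}{8(1+\alpha)^2(2+\alpha)}.$$

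The set $\{\alpha>-1:\Theta<3\}$ is an interval $(\alpha_-,\alpha_+)$, with $\alpha_-\approx-0.859$ and $\alpha_+\approx27.63$. It covers all $-1<\nu\le0.4819$.

**Theorem B.** *For every $\alpha>-1$, condition (W) is necessary for regularity. If $\Theta<3$, it is also sufficient, and all solutions of (1) are bounded in every bounded open set.*

**Theorem C.** *The inequality $\int Lu\cdot\Phi u\ge0$ holds for all $u\in C_c^\infty(\mathbb R^3)^3$ if and only if $\Theta\le3$. If $\Theta<3$, there is $c>0$ such that*

$$\int Lu\cdot\Phi u\,dx\ge\frac12|u(0)|^2+c\int\frac{|\nabla u|^2}{|x|}\,dx. \tag{2}$$

The nearly incompressible case of Theorem A rests on the following fact.

**Theorem D.** *For every $M$ there is a compact obstacle such that the no-slip Stokes flow past it, with unit velocity at infinity, has speed greater than $M$ at some point.*

We do not compute $\alpha_0$, and we do not decide sufficiency for $\alpha\in[\alpha_*,\alpha_-]\cup[\alpha_+,\alpha_0]$.

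### Method

Deng, Li and Liu [DLL] found the spectrum of the elastic Neumann–Poincaré operator on a sphere by splitting vector fields into three families of vector spherical harmonics. We apply this idea to the weighted form, on all concentric spheres at once. Theorem C then reduces to one $2\times2$ determinant. The passage from (2) to sufficiency follows [M1, LM].

The determinant first becomes negative on nearly constant fields. This suggests asking whether an obstacle can amplify a constant field. Section 5 shows that any amplification produces an unbounded solution, and Sections 6 and 7 construct amplifying obstacles.

## 2. Notation

Unlabelled norms of functions are $L^2$ norms. Let $\dot H^1=\{u\in L^6(\mathbb R^3)^3:\nabla u\in L^2\}$ and

$$\mathcal E(u,v)=\int\big(\nabla u:\nabla v+\alpha\operatorname{div}u\operatorname{div}v\big)\,dx.$$

On $\dot H^1$, $\mathcal E(u,u)$ is comparable to $\|\nabla u\|^2$.

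For compact $K$, let $H(K)$ be the closure of $C_c^\infty(\mathbb R^3\setminus K)^3$ in $\dot H^1$. Let $V(K)$ be its divergence-free subspace. Choose $\chi\in C_c^\infty$ equal to $1$ near $K$.

For a vector $e$, let $U_K^\alpha e$ be the unique field in $(1-\chi)e+H(K)$ that is $\mathcal E$-orthogonal to $H(K)$. It is the solution of $Lu=0$ outside $K$ that vanishes on $K$ and tends to $e$ at infinity.

The Stokes flow $U_K^\infty e$ is the unique divergence-free field $u$ in the same affine class with $\int\nabla u:\nabla\varphi=0$ for all $\varphi\in V(K)$. The class contains the divergence-free field $e-\frac12\operatorname{curl}(\chi\,e\times x)$.

## 3. Proof of Theorem C

**Fields supported away from the origin.** Write $x=e^t\omega$. Let $Y$ run over a real orthonormal basis of spherical harmonics, with degree $n$ and $N=n(n+1)$. Expand $u$ in the orthonormal fields

$$Y\omega,\qquad N^{-1/2}\nabla_SY,\qquad N^{-1/2}\nabla_SY\times\omega.$$

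The third is the family $\mathbf T_n$ of [DLL], and the first two span the same plane as their $\mathbf M_n,\mathbf N_{n+1}$. For $n=0$ only the first occurs.

Take the Fourier transform in $t$, with dual variable $\tau$, and call the three coefficients $A,B,C$. The coefficient of $Y$ in $|x|\operatorname{div}u$ is $D=(2+i\tau)A-\sqrt N B$. The three coefficients of $|x|^2Lu$ are

$$\begin{aligned}
&(N+2+\tau^2-i\tau)A-2\sqrt N B+\alpha(1-i\tau)D,\\
&(N+\tau^2-i\tau)B-2\sqrt N A-\alpha\sqrt N D,\\
&(N+\tau^2-i\tau)C.
\end{aligned}$$

Since $dx=|x|^3dt\,d\omega$, Plancherel's theorem gives

$$\int Lu\cdot\Phi u=c_\alpha\sum_Y\int\big(M(A,B)+(N+\tau^2)|C|^2\big)\,d\tau,$$

where, using $s(1+\beta)=2\beta$,

$$M(A,B)=s\big(N+\beta(2+\tau^2)\big)|A|^2+(\beta N+\tau^2)|B|^2-\sqrt N\operatorname{Re}\big[(4\beta+i\alpha(1+s)\tau)A\bar B\big].$$

We identify $M$ with its Hermitian matrix. The identities $1+\beta^2=\alpha^2+2\beta$ and $\alpha^2(1-s)^2=4s\beta\Theta$ give

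$$\frac{\det M}{s\beta}=N(N-2)-(N-2)\tau^2+\tau^4+(3-\Theta)N\tau^2. \tag{3}$$

For $n=1$ this is $\tau^2(\tau^2+6-2\Theta)$. If $\Theta>3$, it is negative for small $\tau\ne0$. The real part of a negative mode, cut off slowly in $t$, then makes the weighted form negative.

Suppose $\Theta\le3$. The diagonal entries of $M$ are positive and (3) is nonnegative for $n\ge1$. The coefficient for $n=0$ is $s\beta(2+\tau^2)$. Hence the form is nonnegative.

Now suppose $\Theta<3$, and let $M^0$ be the matrix for $\alpha=0$. We claim that $M\ge cM^0$ uniformly in $n$ and $\tau$. This is clear for $n=0$.

For $n\ge2$, (3) is at least $\frac12(N(N-2)+\tau^4)$. The traces of $M$ and $M^0$ are comparable to $N+\tau^2$, so the claim follows.

For $n=1$ and $\tau\neq0$, consider the two positive eigenvalues of $(M^0)^{-1}M$. Their product is bounded below by (3). Their sum is

$$\frac{\operatorname{tr}(\operatorname{adj}(M^0)M)}{\tau^2(\tau^2+6)}.$$

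The numerator is a polynomial of degree at most four, and it is even because $M^0$ is real. It vanishes at $\tau=0$, where $M=\beta M^0$ is singular. So the sum is bounded, which proves the claim.

For $u$ supported away from $0$ we have $-\int\Delta u\cdot u/|x|=\int|\nabla u|^2/|x|$. Therefore

$$\int Lu\cdot\Phi u\ge c\int\frac{|\nabla u|^2}{|x|}, \tag{4}$$

with $c>0$ if $\Theta<3$ and $c=0$ if $\Theta=3$.

**General fields.** Let $e=u(0)$. Choose a smooth $\eta_0$ equal to $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$, and put $\eta(x)=\eta_0(T^{-1}\log|x|)$. Apply (4) to $\eta(x/\delta)u(x)$ and let $\delta\to0$. By scaling,

$$\int Lu\cdot\Phi u+\int\eta\,L(\eta e)\cdot\Phi e\ge c\int\frac{|\nabla u|^2}{|x|}.$$

With primes denoting $t$-derivatives, the second integral has the form $\int\eta(c_1\eta'+c_2\eta'')\,dt=c_1/2+O(1/T)$. Moreover,

$$c_1=\int L(\eta e)\cdot\Phi e=-\int L((1-\eta)e)\cdot\Phi e=-|e|^2.$$

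Letting $T\to\infty$ completes the proof. ∎

## 4. Proof of Theorem B

### Sufficiency

Let $\Theta<3$, and let $u$ solve (1), extended by zero. Take $r$ so small that $f=0$ in $B_{2r}$. Let $\eta\in C_c^\infty(B_{2r})$ be a standard cutoff equal to $1$ on $B_r$. For $y\in\Omega\cap B_{r/2}$, put $\Phi_y=\Phi(\cdot-y)$.

Since $u$ is smooth near $y$, approximation gives (2), centred at $y$, for the field $\eta u$, with left side $\mathcal E(\eta u,\Phi_y\eta u)$. The equation gives $\mathcal E(u,\eta^2\Phi_yu)=0$. These two expressions differ only by terms containing $\nabla\eta$. Hence

$$|u(y)|^2+\int_{B_r}\frac{|\nabla u|^2}{|x-y|}\le C\int_{B_{2r}\setminus B_r}\Big(\frac{|\nabla u|^2}{r}+\frac{|u|^2}{r^3}\Big). \tag{5}$$

The same estimate holds at every boundary point, so $u$ is bounded. Letting $y\to0$ also gives $\int|\nabla u|^2/|x|<\infty$.

Put $A_j=\{2^{-j-1}\le|x|\le2^{-j}\}$ and $w_j=2^j\operatorname{cap}(A_j\setminus\Omega)\le C$. By subadditivity, (W) is equivalent to $\sum w_j=\infty$. The capacitary Poincaré inequality [M2, Ch. 14] states that

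$$w_j4^j\int_{A_j}|u|^2\le C\int_{A_j}|\nabla u|^2.$$

With (5), it gives for large $j$

$$w_j\sup_{\Omega\cap B_{2^{-j-2}}}|u|^2\le C\int_{A_j}\frac{|\nabla u|^2}{|x|}.$$

The right side is summable and the suprema decrease. Under (W) they must tend to zero.

### Necessity

Let $\alpha>-1$ and suppose (W) fails. Put

$$\kappa(r)=r+r^{-1}\operatorname{cap}(\overline{B_r}\setminus\Omega).$$

Then $\sum_j\kappa(\sigma^j)<\infty$ for every $\sigma\in(0,1)$. Choose $\theta_r\in C_c^\infty$ equal to $1$ near $\overline{B_r}\setminus\Omega$, with $\|\nabla\theta_r\|^2\le r\kappa(r)$.

Suppose $u\in H_0^1(\Omega)^3$ and $Lu=0$ in $\Omega\cap B_r$. Set $D(r)^2=r^{-1}\int_{B_r}|\nabla u|^2$. For $\psi\in C_c^\infty(B_r)^3$ we have $\mathcal E(u,\psi)=\mathcal E(u,\theta_r\psi)$. By Sobolev's inequality,

$$|\mathcal E(u,\psi)|\le Cr\,\kappa(r)^{1/2}D(r)\big(\|\psi\|_\infty+r\|\nabla\psi\|_\infty\big). \tag{6}$$

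Fix $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and put $\chi_r=\chi(\cdot/r)$. Define a mean $m(r)$ by

$$m(r)\cdot e=\int u\cdot L\big((1-\chi_r)\Phi e\big).$$

Its kernel is supported in $B_r$, is $O(r^{-3})$, and reproduces constants. Taking $\psi=(\chi_r-\chi_{\sigma r})\Phi e$ in (6) gives

$$|m(\sigma r)-m(r)|\le C_\sigma\kappa(r)^{1/2}D(r). \tag{7}$$

We claim that, for some fixed $\sigma<1/4$ and all sufficiently small $\kappa(r)$,

$$D(\sigma r)\le\tfrac12D(r)+C\kappa(r)^{1/2}|m(r)|. \tag{8}$$

Rescale $B_r$ to $B_1$, and write $D,m,\kappa,\theta$ for the corresponding quantities. Let $b$ be the average of $u$ on $B_{2\sigma}$, so that $|b|\le|m|+C_\sigma D$. Testing with $\eta^2(u-(1-\theta)b)$, where $\eta$ is a cutoff between $B_\sigma$ and $B_{2\sigma}$, gives the Caccioppoli estimate

$$\|\nabla u\|_{L^2(B_\sigma)}\le C\sigma^{-1}\|u-b\|_{L^2(B_{2\sigma})}+C\kappa^{1/2}|b|.$$

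If $\kappa$ is small in terms of $\sigma$, then

$$\|u-b\|_{L^2(B_{2\sigma})}\le C_0\sigma^{5/2}D,$$

with $C_0$ independent of $\sigma$. Otherwise take a violating sequence with $D=1$ and $\kappa\to0$. After subtracting constants, a subsequence converges in $L^2(B_1)$. By (6), the limit solves $Lv=0$ in $B_1$, with $\|\nabla v\|\le1$. For large $C_0$ this contradicts the interior gradient estimate.

Thus $D(\sigma)\le C\sigma D+C_\sigma\kappa^{1/2}(|m|+D)$, which proves (8).

Use the index $j$ for the radius $r_j=\sigma^j$, and put $\delta_J^2=\sum_{j\ge J}\kappa_j$. Suppose $J$ is large and $Lu=0$ in $\Omega\cap B_{r_J}$. By (8),

$$\Big(\sum_{j=J}^nD_j^2\Big)^{1/2}\le2D_J+C\delta_J\max_{J\le j\le n}|m_j|.$$

Sum (7), use Cauchy–Schwarz, and absorb the maximum. This gives

$$\sup_{j\ge J}|m_j-m_J|\le C\delta_J\,(D_J+|m_J|). \tag{9}$$

Now fix a unit vector $e$, and let $U=U_K^\alpha e$ with $K=\overline{B_{r_{J-1}}}\setminus\Omega$. Comparison with $(1-\theta_{r_{J-1}})e$ gives $\|\nabla U\|^2\le Cr_{J-1}\kappa_{J-1}$. By Sobolev's inequality, the field $\chi_{r_{J-1}}U\in H_0^1(\Omega)^3$ therefore satisfies

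$$D_J+|m_J-e|\le C\kappa_{J-1}^{1/2}.$$

In $\Omega$, its image under $L$ is an $L^2$ function that vanishes in $B_{r_J}$. Approximate this function in $L^2$ by $f\in C_c^\infty(\Omega\setminus\overline{B_{r_J}})^3$.

For large $J$ we obtain a solution $u$ of (1) with $D_J+|m_J-e|\le1/4$. By (9), $|m_j|\ge1/2$ for all $j\ge J$. Hence $u$ does not tend to $0$ at the origin. ∎

## 5. Amplification produces unbounded solutions

**Proposition 1.** *Let $-1<\alpha<\infty$. Suppose the matrix $U_K^\alpha(x_0)$ has operator norm greater than $1$ for some compact $K$ and some $x_0\notin K$. Then the conclusion of Theorem A holds for this $\alpha$.*

*Proof.* We omit the superscript $\alpha$. Since $U_K$ vanishes on the bounded components of $\mathbb R^3\setminus K$, the point $x_0$ lies in the unbounded one. Exhaust that component by smooth exterior domains. The corresponding solutions converge in energy, hence locally uniformly. We may therefore assume that $K$ is the closure of a smooth bounded open set with connected complement.

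Translate so that $x_0=0$ and $K\subset\{1/M<|x|<M\}$ for some $M$. Write $U_K(0)=RS$, with $R$ orthogonal and $S$ symmetric positive semidefinite. Then $S$ has an eigenvalue greater than $1$.

For small $q>0$, put

$$K^j=q^{j+1/2}R^jK\quad(j\ge0),\qquad \Omega=B_1\setminus\Big(\{0\}\cup\bigcup_jK^j\Big).$$

The sets $K^j$ lie in disjoint spherical shells inside $B_{1/2}$. Hence $\Omega$ is connected and has the geometric properties in Theorem A.

For $g\in X=H^{1/2}(\partial B_1;\mathbb C^3)$, let $u_g$ be the variational solution of $Lu=0$ in $\Omega$ with data $g$ on $\partial B_1$ and zero data on the rest of the boundary. Define $T_q:X\to X$ by

$$T_qg(x)=R^{-1}u_g(qRx),\qquad |x|=1.$$

Self-similarity and uniqueness give

$$u_{T_qg}(x)=R^{-1}u_g(qRx),\qquad x\in\Omega. \tag{10}$$

Let $h_g$ be the solution in the full ball with data $g$, and let $T_0g$ be the constant $Sh_g(0)$. We show that $T_q\to T_0$ in operator norm as $q\to0$.

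Let $\|g\|_X\le1$, and let $v_g$ be the solution with the single obstacle $K^0$. Cutting off $h_g$ at scale $\sqrt q$ and using minimality gives $\|\nabla(v_g-h_g)\|^2\le C\sqrt q$. Thus the fields $(v_g-h_g)(\sqrt q\,\cdot)$, extended by zero, are bounded in $\dot H^1$.

Along any sequence with $q\to0$ and $h_g(0)\to e$, each weak limit $w$ satisfies the conditions that define $e+w=U_Ke$. Interior estimates then give

$$v_g(\sqrt q\,\cdot)-U_K(\cdot)h_g(0)\to0\quad\text{in }C^1(B_{1/(2M)}), \tag{11}$$

uniformly in $g$.

The remaining obstacles lie in $B_{Mq^{3/2}}$. By (11), cutting off $v_g$ at that scale gives $\|\nabla(u_g-v_g)\|^2\le Cq^{3/2}$. After rescaling by $q$, this energy is $O(q^{1/2})$. The Sobolev and trace inequalities, together with (11), now prove $T_q\to T_0$.

The operator $T_0$ has finite rank and an eigenvalue greater than $1$. Isolated eigenvalues of finite multiplicity persist under small norm perturbations. So for small $q$ there are $g\ne0$ and $|\lambda|>1$ with $T_qg=\lambda g$. By (10),

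$$|u_g((qR)^jx)|=|\lambda|^j|u_g(x)|.$$

Hence the real or the imaginary part $u$ of $u_g$ is unbounded near $0$. Take $\eta\in C_c^\infty(B_1)$ equal to $1$ on $B_{3/4}$. Then $\eta u\in H_0^1(\Omega)^3$ and $L(\eta u)\in C_c^\infty(\Omega)^3$. ∎

## 6. Proof of Theorem D

A wire of radius $b$ in a slow viscous stream feels a pressure of order $1/b$, up to a logarithm. This viscous effect is familiar from very small Pitot tubes [B]. We tap the pressure through many pores, collect the flux in a thicker pipe, and drive it through one hole of radius $\rho\gg b$. The speed in the hole will be of order $\rho/b$, again up to a logarithm.

Let $1/\varepsilon$ be a large integer and $\Lambda=\log(1/\varepsilon)$. Put

$$N=\varepsilon^{-12},\quad \ell=\varepsilon^{14},\quad a=\varepsilon^{15},\quad \rho=\varepsilon^{20},\quad b=\varepsilon^{21},\quad \delta=\varepsilon^{24}.$$

Then

$$N\ell=\varepsilon^2,\qquad \frac a\ell=\varepsilon,\qquad \frac N{\delta^3}=\frac1{b^4}=\frac{N^2}{a^4}=\frac{N^2}{\rho^3}. \tag{12}$$

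Constants in this section do not depend on $\varepsilon$.

Use cylindrical coordinates $(r,\theta,z)$. Let $\Gamma_i$ be the circle $r=R_i$, $z=0$, with $R_1=1$ and $R_2=1+\ell$. Let $d_i$ be the distance to $\Gamma_i$. Put $a_1=a$, $a_2=b$ and $\theta_j=2\pi j/N$. Define two solid tori and $N$ beads joining them:

$$T_i=\{d_i\le a_i\},\qquad W_j=\{d_1\le2\ell,\ |\theta-\theta_j|\le\ell\}.$$

Let $K_0$ be their union, and let $G=\mathbb R^3\setminus K_0$. This is a connected exterior Lipschitz domain.

Let $u_0=U_{K_0}^\infty e_3$. It has a unique pressure $p_0\in L^2(G)$ [G, Ch. V]. By uniqueness, $u_0$ and $p_0$ are invariant under rotation by $2\pi/N$, and $p_0$ is odd in $z$.

### Step 1. An approximation of $u_0$

We use rings of Stokeslets and doublets, as in the classical singularity method [CW]. Put

$$h_i(x)=\int_{\Gamma_i}\frac{ds_y}{|x-y|},\qquad S_i=h_ie_3-z\nabla h_i-\frac{a_i^2}{2}\nabla\partial_zh_i,\qquad \pi_i=-2\partial_zh_i.$$

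Off $\Gamma_i$ we have $\Delta S_i=\nabla\pi_i$ and $\operatorname{div}S_i=0$.

In terms of the complete elliptic integral $\mathsf K$,

$$h_i=\frac{4R_i\,\mathsf K(k)}{\sqrt{(r+R_i)^2+z^2}},\qquad 1-k^2=\frac{d_i^2}{(r+R_i)^2+z^2}.$$

The expansion of $\mathsf K$ at $k=1$ gives

$$h_i=2\log(8R_i/d_i)+A_i\log d_i+B_i,$$

where $A_i,B_i$ are smooth near $\Gamma_i$, uniformly in $\varepsilon$, and vanish on it.

Put $y_i=(r-R_i)e_r+ze_3$. For $a_i\le d_i\le10\ell$, differentiation gives

$$|\nabla^k(S_i-S_i^0)|\le C_k\varepsilon d_i^{-k},\qquad |\pi_i-4z/d_i^2|\le C\Lambda, \tag{13}$$

where

$$S_i^0=\Big(2\log\frac8{d_i}+\frac{a_i^2}{d_i^2}\Big)e_3+2\Big(1-\frac{a_i^2}{d_i^2}\Big)\frac{z\,y_i}{d_i^2}.$$

On $\partial T_i$, with outward normal $\mathbf n$,

$$S_i^0=c_ie_3,\quad c_i=2\log(8/a_i)+1,\qquad \partial_{\mathbf n}S_i^0=\frac4{a_i}(\mathbf n_3\mathbf n-e_3). \tag{14}$$

Choose $F_1,F_2$ so that

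$$c_1F_1+2\log(8/\ell)F_2=1,\qquad 2\log(8/\ell)F_1+c_2F_2=1.$$

The matrix of this system is $\Lambda\begin{pmatrix}30&28\\28&42\end{pmatrix}+O(1)$. Hence $F_1\sim1/(34\Lambda)$ and $F_2\sim1/(238\Lambda)$.

Set $v=e_3-F_1S_1-F_2S_2$, with pressure $\pi=-F_1\pi_1-F_2\pi_2$. On $a_i\le d_i\le2a_i$, the field of the other ring is $2\log(8/\ell)e_3+O(\varepsilon)$, also after scaled differentiation. Thus, in that region,

$$\big|\nabla^k\big(v+F_i(S_i^0-c_ie_3)\big)\big|\le C_k\varepsilon a_i^{-k}. \tag{15}$$

In particular, $v$ and its scaled tangential derivatives are $O(\varepsilon)$ on $\partial T_i$.

We claim that

$$\|\nabla(u_0-v)\|_{L^2(G)}\le C\varepsilon. \tag{16}$$

The field $v$ is axisymmetric without swirl. Its flux through each $\partial T_i$ is zero, because $v\cdot\mathbf n$ is odd in $z$. So outside the tori $v=\operatorname{curl}(\psi\nabla\theta)$, with a single-valued stream function $\psi(r,z)$.

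On the circle $d_i=a_i$, subtract a constant from $\psi$ so that it vanishes at one point. Extend its value and normal derivative linearly in $d_i$, and cut off before $d_i=2a_i$. The resulting function $\psi_i$ satisfies $|\nabla^k\psi_i|\le C\varepsilon a_i^{1-k}$ for $k\le2$. Therefore $\zeta_i=\operatorname{curl}(\psi_i\nabla\theta)$ equals $v$ on $\partial T_i$, and $\|\nabla\zeta_i\|_{L^2(G)}\le C\varepsilon$.

Extend $\tilde v=v-\zeta_1-\zeta_2$ by zero into the tori. Since $F_i=O(1/\Lambda)$, (13) gives

$$|\tilde v|\le C\ \text{ on }\{d_1\le4\ell\},\qquad \int_{d_1\le4\ell}|\nabla\tilde v|^2\le C.$$

In this region $\tilde v$ has a stream function $\tilde\psi=O(\ell)$.

Let $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$. Let $m(\theta)$ be a cutoff equal to $1$ on the intervals $|\theta-\theta_j|\le\ell$, supported in the doubled intervals, with $|m'|\le C/\ell$. Put

$$\zeta_3=m(\theta)\operatorname{curl}\big(\chi(d_1/\ell)\,\tilde\psi\,\nabla\theta\big).$$

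This field is divergence-free, equals $\tilde v$ on the beads, and vanishes on the tori. By axisymmetry of $\tilde v$, we have $\|\nabla\zeta_3\|^2\le CN\ell=C\varepsilon^2$.

Thus $u_0-(\tilde v-\zeta_3)\in V(K_0)$. In $G$, the field $u_0-v$ is orthogonal to $V(K_0)$. Its gradient norm is therefore at most that of $\zeta_1+\zeta_2+\zeta_3$. This proves (16).

### Step 2. Choice of the pores

Consider the cells

$$Z_\vartheta=\{b<d_2<2b,\ |\theta-\vartheta|<b\},\qquad \frac{\pi}{2N}\le\vartheta\le\frac{3\pi}{2N}.$$

There are at least $c/(Nb)$ disjoint such cells, and each has $N$ disjoint rotated copies. By (16) and rotational symmetry, we can fix $\vartheta$ so that

$$\int_{Z_\vartheta}|\nabla(u_0-v)|^2\le C\varepsilon^2b.$$

Rescale this cell by $1/b$. Its geometry is then uniformly controlled. The Stokes solution $u_0-v$ has gradient norm $O(\varepsilon)$ there. By (15), its boundary values on the rescaled $\partial T_2$ are $O(\varepsilon)$ in $C^3$.

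Local boundary regularity for the Stokes system [G, Ch. IV] bounds the velocity gradient and the oscillation of the pressure, on a smaller cell, by these two quantities. The pressure $p_0-\pi$ is odd in $z$, so its oscillation controls its size. Scaling back,

$$|\nabla(u_0-v)|+|p_0-\pi|\le C\varepsilon/b\quad\text{on }\partial T_2\cap\{|\theta-\vartheta|\le b/2\}.$$

Let $x_j^\pm$ be the point $r=1+\ell$, $\theta=\theta_j+\vartheta$, $z=\pm b$. Define the pores

$$M_j^\pm=\partial T_2\cap B_\delta(x_j^\pm).$$

Put $P=4F_2/b$, so that $P\ge c/(b\Lambda)$. By (14), $\nabla S_2^0(x_j^\pm)=0$. Combining this with (13), (15) and $\delta/b=\varepsilon^3$ gives

$$|\nabla u_0|+|p_0\pm P|\le C\varepsilon\Lambda P\quad\text{on }M_j^\pm. \tag{17}$$

### Step 3. The hollow obstacle

Let $x_*=(1,0,0)$ and $\Sigma=B_\rho(x_*)\cap\{z=0\}$. Define

$$K=\Big(\partial K_0\setminus\bigcup_{j,\pm}M_j^\pm\Big)\cup\Big((K_0\cap\{z=0\})\setminus\Sigma\Big).$$

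The solid has been hollowed out and divided into an upper and a lower chamber. Each chamber opens to the outside through $N$ pores, and the two communicate through $\Sigma$.

For $\varphi\in V(K)$, put $Q(\varphi)=\int_\Sigma\varphi_3$. The divergence theorem in the two chambers gives

$$\sum_j\int_{M_j^\pm}\varphi\cdot\mathbf n=\pm Q(\varphi). \tag{18}$$

Give $V(K)$ the norm $\|\nabla\varphi\|$, and write $\|Q\|_*$ for the dual norm.

**Lemma 2.** $\|Q\|_*^2\ge cN\delta^3=c\rho^3$.

*Proof.* Let $\gamma$ be a closed curve in $\mathbb R^3\setminus K$, parametrized by arclength $\tau$ and made of at most sixteen segments and circular arcs. Put $\sigma(\tau)=\frac12\operatorname{dist}(\gamma(\tau),K)$. Fix $\chi_0\in C_c^\infty(B_1)$ with integral $1$, and define

$$\varphi_\gamma(x)=\int(\gamma'+\sigma'\xi)\,\sigma^{-3}\chi_0(\xi)\,d\tau,\qquad \xi=\frac{x-\gamma(\tau)}{\sigma(\tau)}.$$

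This is the $\chi_0$-average over $\xi$ of the unit currents along the closed curves $\gamma+\sigma\xi$. It is therefore divergence-free and belongs to $C_c^\infty(\mathbb R^3\setminus K)^3$. Its flux through $\Sigma$ is the intersection number of $\gamma$ with $\Sigma$.

If $|x-\gamma(\tau)|<\sigma(\tau)$, then $\sigma(\tau)$ is comparable to $\operatorname{dist}(x,K)$. Hence $\int\mathbf 1_{|x-\gamma|<\sigma}\,\sigma^{-1}d\tau\le C$. Cauchy–Schwarz gives

$$|\nabla\varphi_\gamma(x)|^2\le C\int\mathbf 1_{|x-\gamma|<\sigma}\,\sigma^{-7}d\tau,\qquad\text{so}\qquad \|\nabla\varphi_\gamma\|^2\le C\int\sigma^{-4}d\tau.$$

The same bound holds for the contribution of any part of the curve.

For $j=1,\dots,N$, the upper half of the curve $\gamma_j$ starts at $x_*$ and follows the pieces below.

| Piece | $\sigma\gtrsim$ | $\int\sigma^{-4}\lesssim$ |
|---|---|---|
| 1. Up to $z=a/2$ | $\rho+z$ | $\rho^{-3}$ |
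| 2. Along $r=1$ to $\theta=\theta_j$ | $a$ | $a^{-4}$ |
| 3. Radially to $r=1+\ell$ | $a$ | $\ell a^{-4}$ |
| 4. Down to $z=b/2$ | $z$ | $b^{-3}$ |
| 5. Along $r=1+\ell$ to $\theta=\theta_j+\vartheta$ | $b$ | $N^{-1}b^{-4}$ |
| 6. Up through $x_j^+$ to $z=2b$ | $\delta+\lvert z-b\rvert$ | $\delta^{-3}$ |
| 7. Radially outward by $2b$ | $b$ | $b^{-3}$ |
| 8. Down to $z=0$ | $b$ | $b^{-3}$ |

Close the curve by reflection in $z=0$. Then $\varphi=\sum_j\varphi_{\gamma_j}$ has $Q(\varphi)=N$.

For pieces 1–2 and their reflections, sum over $j$ by the triangle inequality. The contributions of the other pieces have disjoint supports for different $j$. By (12),

$$\|\nabla\varphi\|^2\le CN^2(\rho^{-3}+a^{-4})+CN(\ell a^{-4}+b^{-3}+N^{-1}b^{-4}+\delta^{-3})\le CN\delta^{-3}.$$

Hence $\|Q\|_*^2\ge N^2/\|\nabla\varphi\|^2\ge cN\delta^3$. ∎

### Step 4. The speed in the hole

Let $u=U_K^\infty e_3$. Since $K\subset K_0$, we have $w=u-u_0\in V(K)$.

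For $\varphi\in C_c^\infty(\mathbb R^3\setminus K)^3$, integration by parts gives

$$-\int_G(\nabla u_0:\nabla\varphi-p_0\operatorname{div}\varphi)=\sum_{j,\pm}\int_{M_j^\pm}(\partial_{\mathbf n}u_0-p_0\mathbf n)\cdot\varphi.$$

By density this holds on $H(K)$. Using (17), (18) and the orthogonality of $u$ to $V(K)$, we obtain for $\varphi\in V(K)$

$$\int\nabla w:\nabla\varphi=2P\,Q(\varphi)+\mathcal R(\varphi),\qquad |\mathcal R(\varphi)|\le C\varepsilon\Lambda P\sum_{j,\pm}\int_{M_j^\pm}|\varphi|.$$

The field $\varphi$ vanishes on the wall around each pore. The scaled Poincaré and trace inequalities therefore give

$$\int_{M_j^\pm}|\varphi|\le C\delta^{3/2}\|\nabla\varphi\|_{L^2(B_{2\delta}(x_j^\pm))}.$$

These balls are disjoint, so

$$|\mathcal R(\varphi)|\le C\varepsilon\Lambda P\,(N\delta^3)^{1/2}\|\nabla\varphi\|.$$

Take $\varphi$ to be the Riesz representative of $Q$. By Lemma 2, for small $\varepsilon$,

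$$Q(w)\ge(2-C\varepsilon\Lambda)\,P\|Q\|_*^2\ge cP\rho^3.$$

Since $u_0=0$ inside $K_0$, we have $u=w$ on $\Sigma$. Hence

$$\sup_\Sigma|u|\ge cP\rho\ge\frac{c}{\varepsilon\log(1/\varepsilon)}.$$

The right side tends to infinity as $\varepsilon\to0$. This proves Theorem D. ∎

## 7. Proof of Theorem A

**Large $\alpha$.** By Theorem D, fix $K$ and $x_0\notin K$ with $|U_K^\infty(x_0)e_3|>2$. Put $u^\alpha=U_K^\alpha e_3$. Minimality gives

$$\|\nabla u^\alpha\|^2+\alpha\|\operatorname{div}u^\alpha\|^2\le\|\nabla u^\infty\|^2.$$

As $\alpha\to\infty$, every weak limit is admissible, divergence-free and orthogonal to $V(K)$. It therefore equals $u^\infty$.

The fields are biharmonic off $K$, so the convergence is locally uniform there. Thus $|u^\alpha(x_0)|>1$ for all large $\alpha$, and Proposition 1 applies.

**The range $-1<\alpha<\alpha_*$.** This condition is equivalent to $0<s<3-2\sqrt2$. We use the classical plane-wave formula

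$$\Phi(x)=\frac1{8\pi^2}\int_{S^2}(I+\alpha\,\xi\otimes\xi)^{-1}\,\delta_0(x\cdot\xi)\,d\xi,$$

where $\delta_0$ is the Dirac mass.

Let $J$ be the symmetric matrix with eigenvalue $1$ along a unit vector $\omega'$ and eigenvalue $t>0$ on its orthogonal complement. Put $K=J\overline{B_1}$, and let $\mu$ be the image under $J$ of normalized surface measure on $S^2$.

The image of $\mu$ under $y\mapsto y\cdot\xi$ is uniform on $[-|J\xi|,|J\xi|]$. Consequently, on $K$, the potential $\Phi*\mu$ equals the constant positive definite matrix

$$M_t=\frac1{16\pi^2}\int_{S^2}(I+\alpha\,\xi\otimes\xi)^{-1}\frac{d\xi}{|J\xi|}.$$

It follows that $U_K^\alpha=I-(\Phi*\mu)M_t^{-1}$. For a unit vector $e$,

$$|U_K^\alpha(r\omega)e|^2=1-\frac2r\,\Phi(\omega)e\cdot M_t^{-1}e+O(r^{-2})\qquad(r\to\infty). \tag{19}$$

As $t\to0$, the normalized measure $d\xi/|J\xi|$ concentrates uniformly on the great circle orthogonal to $\omega'$. So positive multiples of $M_t$ converge to $\Phi(\omega')$.

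A positive definite matrix whose extreme eigenvalues have ratio $s$ can turn a vector through the angle $\arccos\big(2\sqrt s/(1+s)\big)$. For $s<3-2\sqrt2$ this angle exceeds $\pi/4$. Choose $\omega,\omega'$ in a plane containing $e$, so that $\Phi(\omega)$ and $\Phi(\omega')^{-1}$ turn $e$ through this angle in opposite directions. Then

$$\Phi(\omega)e\cdot\Phi(\omega')^{-1}e<0.$$

For small $t$ and then large $r$, the quantity (19) exceeds $1$. Proposition 1 applies again. ∎
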